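\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Winding annuli and the Bergman projection]
{Winding annuli and regularity of the Bergman projection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smoothly bounded pseudoconvex domain in $\C^n$, the worm included, is a
transversal hyperplane section of a smoothly bounded pseudoconvex domain in
$\C^{n+1}$ whose $\dbar$-Neumann operator is compact and whose Bergman
projection preserves all Sobolev spaces. In contrast, Condition $R$ fails on
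every smoothly bounded pseudoconvex Hartogs domain in $\C^2$ whose boundary
contains an annulus along which the normal winds. In each dimension at least
three we obtain two domains with the same weakly pseudoconvex set, tangent to
infinite order along it, exactly one of which satisfies Condition $R$.
\end{abstract}

\maketitle

\section*{Introduction}

The smooth worm domains of Diederich and Forn\ae ss \cite{DF77a} are
\begin{equation*}
\mathcal{W}=\Big\{(z_1,z_2)\in\C^2:
 \big|z_1-e^{i\log|z_2|^2}\big|^2<1-\phi(\log|z_2|^2)\Big\},
\end{equation*}
where $\phi\ge0$ is a suitable smooth convex function with zero set $[-a,a]$.
They are bounded and pseudoconvex, and their boundaries contain an annulus in
$\{z_1=0\}$ along which the normal turns. Following work of Kiselman
\cite{Ki91}, Barrett \cite{Ba92} showed that the Bergman projection of
$\mathcal{W}$ is unbounded on the Sobolev space $W^s$ for $s\ge\pi/(2a)$.
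Christ \cite{Ch96} then showed that it does not preserve
$C^\infty(\overline{\mathcal W})$; that is, Condition $R$ of Bell and Ligocka
\cite{BL80} fails. Sobolev irregularity on worms of higher dimension was proved
in \cite{BaS12}. The obstruction comes from poles in the Fourier--Laplace
transform of the Bergman kernel of a model domain. Barrett, Ehsani and Peloso
\cite{BEP} cancelled these poles on the model, one rotational frequency at a
time, by passing to an oblique projection.

Here we keep the orthogonal projection and ask when the winding is an
obstruction. Boas and Straube proved regularity on pseudoconvex Hartogs domains
in $\C^2$ on whose critical set the normal does not wind \cite{BS92}. They later
expressed the winding as a de Rham class and showed that its vanishing is
sufficient for regularity in a much wider setting \cite{BS93}. We show that, for
Hartogs domains in $\C^2$, winding always destroys Condition $R$. In higher
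dimension it need not, and the outcome cannot be read off from the Taylor
expansion of the boundary along its weakly pseudoconvex points.

A domain in $\C^2$ is \emph{Hartogs} if it is invariant under the rotations
$z_2\mapsto e^{i\alpha}z_2$. A \emph{winding annulus} is a subset
$\{z_1=b,\ r_1\le|z_2|\le r_2\}$ of its boundary, $0<r_1<r_2$, on which the
unit normal is not constant.

Let $\Omega\subset\C^n$ be any smoothly bounded pseudoconvex domain. We fix a
defining function $\rho$ of Diederich--Forn\ae ss type, normalized as in
\eqref{DF} below and rotation invariant if $\Omega$ is Hartogs. For $d\ge1$ we
define domains in $\C^{n}_z\times\C^d_w$ by
\begin{equation*}
\Omega^{\pm}=\Big\{\rho(z)+\exp\big(-|w|^{-2/\mu^{\pm}(z)}\big)<0\Big\},
\qquad \mu^+(z)=1+|z|^2,\quad \mu^-(z)=1,
\end{equation*}
where the exponential is given the value $0$ at $w=0$.

\begin{main}
Let $\Omega$ and $\Omega^\pm$ be as above.
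\begin{enumerate}
\item[(a)] The domains $\Omega^\pm$ are smoothly bounded and pseudoconvex, and
$\{w=0\}$ cuts each of them transversally in $\Omega$. Both have weakly
pseudoconvex set $\Sigma=b\Omega\times\{0\}$, and their defining functions agree
to infinite order along $\Sigma$.
\item[(b)] The $\dbar$-Neumann operators $N_q$, $q\ge1$, of $\Omega^+$ are
compact. The Bergman projection of $\Omega^+$ is bounded on $W^s(\Omega^+)$ for
every $s\ge0$.
\item[(c)] If $\Omega\subset\C^2$ is a Hartogs domain whose boundary contains a
winding annulus, then Condition $R$ fails on $\Omega$ and on $\Omega^-$. On each
of them some function in $C_0^\infty$ has a Bergman projection that is not
smooth up to the boundary.
\end{enumerate}
\end{main}

Part (b) has no hypothesis on $\Omega$. Thus whatever occurs in the boundary of
a smooth pseudoconvex domain occurs, one dimension higher, in the boundary of a
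globally regular one. Taking $\Omega=\mathcal W$, we see that the vanishing of
the Boas--Straube class is not necessary for regularity, and that Condition $R$
does not pass to transversal hyperplane sections. Part (c) is a converse to the
theorem of \cite{BS92}. It assumes nothing about the ends of the annulus or the
rest of the boundary. It contains Christ's theorem, which is not used in the
proof.

The closest earlier result to (b) is due to Wang, Yuan and Zhang \cite{WYZ}, who
showed by example that an analytic disc in the boundary need not rule out
compactness. A disc does rule it out when the Levi form has corank one along it
\cite{SS06}. Our proof of (b) builds Kohn's weight $e^{-t|z|^2}$ \cite{Ko73}
into the volume of the fibers, with $t$ tending to infinity at $b\Omega$. The
passage between weights and fibered domains is the Forelli--Rudin construction
\cite{Li89}. For (c) we use the reduction to a strip of \cite{Ki91,Ba92}, and
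Christ's idea of turning qualitative smoothness into a uniform estimate. We
obtain that estimate by a compactness argument of the kind familiar for elliptic
problems on cylindrical ends, without pseudodifferential operators.

\section{The domains $\Omega^+$ and $\Omega^-$}
\label{domains}

For $X\in\C^n$ we write $X\psi=\sum\psi_{z_j}X_j$ and
$H\psi(X)=\sum\psi_{z_j\overline z_k}X_j\overline X_k$. By \cite{DF77b} there
are a smooth defining function $\rho$ and $\eta\in(0,1)$ such that
$-(-\rho)^\eta$ is strictly plurisubharmonic on $\Omega$. We extend $\rho$ to be
positive off $\overline\Omega$ and multiply it by a small constant. Then
$L=-\log(-\rho)$ satisfies
\begin{equation}
\label{DF}
HL(X)>\eta|XL|^2\quad (X\ne0),\qquad L\ge 4/\eta\qquad\text{on }\Omega .
\end{equation}
These conditions are convex in $L$. If $\Omega$ is Hartogs, averaging $L$ over
the rotations therefore gives an invariant $\rho$ with the same properties.

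Put $\ell=\log L>1$ and $\varphi^\pm=\mu^\pm\ell$. Then
\begin{equation*}
\Omega^\pm=\{(z,w):z\in\Omega,\ |w|^2<e^{-\varphi^\pm(z)}\}.
\end{equation*}

\begin{lemma}
\label{hessian}
The function $\varphi^-$ is strictly plurisubharmonic, and
\begin{equation*}
H\varphi^+(X)\ge\frac{\ell}{2}|X|^2+\frac{\eta}{4L}|XL|^2 .
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{DF},
$H\ell(X)=L^{-1}HL(X)-L^{-2}|XL|^2>\frac{3\eta}{4L}|XL|^2$ for $X\neq 0$. This
proves the first claim. Writing $\mu=\mu^+$, we also get
\begin{equation*}
H\varphi^+(X)\ge\ell|X|^2-\frac{2|z||X||XL|}{L}+\frac{3\mu\eta}{4L}|XL|^2 .
\end{equation*}
The middle term is at most
$\frac{\mu\eta}{2L}|XL|^2+\frac{2|z|^2}{\mu\eta L}|X|^2$ in absolute value, and
$\frac{2|z|^2}{\mu\eta L}\le\frac12$.
\end{proof}

\begin{proof}[Proof of part (a)]
The functions $\exp(-|w|^{-2/\mu^\pm})$ are smooth and vanish to infinite order
on $\{w=0\}$. At a boundary point with $w=0$ the differential of the defining
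function is $d\rho$. At one with $w\ne0$ its $w$-gradient is nonzero. This gives
smoothness, transversality and the agreement to infinite order.

Where $w\neq0$ we use the defining function $r=\log|w|^2+\varphi$, with
$\varphi=\varphi^\pm$. A vector $(X,Y)\in\C^n\times\C^d$ is complex tangential
when $X\varphi=-\langle Y,w\rangle/|w|^2$. Its Levi form is then
\begin{equation}
\label{levi}
\mathcal L(X,Y)=H\varphi(X)+\frac{|Y|^2}{|w|^2}-|X\varphi|^2\ \ge\ H\varphi(X).
\end{equation}
This is positive unless $X=0$ and $Y=0$. So the boundary is strongly
pseudoconvex off $\Sigma$, and pseudoconvex on $\Sigma$ by continuity. On
$\Sigma$ the $w$-directions are Levi null.
\end{proof}

Let $P^\pm$ be the Bergman projection of $\Omega^\pm$, and let
$v^\pm=e^{-d\varphi^\pm}$. The volume of the fiber over $z$ is a constant times
$v^\pm(z)$. For a weight $v$ on $\Omega$, let $P_v$ and $K_v$ denote the
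orthogonal projection of $L^2(\Omega,v)$ onto its holomorphic functions and the
corresponding kernel. The mean value property on the fibers gives
\begin{equation}
\label{FR}
P^\pm f=P_{v^\pm}f,\qquad
K_{\Omega^\pm}\big((z,w),(p,0)\big)=\mathrm{const}\cdot K_{v^\pm}(z,p),
\end{equation}
for every $f\in L^2(\Omega,v^\pm)$, regarded as a function independent of $w$.

\section{Mapping properties on $\Omega^+$}
\label{plus}

For $(0,1)$-forms $u$ in $\mathrm{Dom}(\dbar)\cap\mathrm{Dom}(\dbar^*)$ on
$\Omega^+$, put $Q(u)=\|\dbar u\|^2+\|\dbar^*u\|^2$.

\begin{prop}
\label{basic}
There is a constant $C$ such that
\begin{equation*}
\int_{\Omega^+}\ell(z)\,|u|^2\,dV\le C\,Q(u).
\end{equation*}
\end{prop}

\begin{proof}
By density \cite[Proposition 2.3]{St10} we may assume that $u$ is smooth on the
closure. Write $\varphi=\varphi^+$, and let $R(z)=e^{-\varphi(z)/2}$ be the
radius of the fiber. Note that $R^2\le1/L$.

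On the boundary the coefficient vector $(X,Y)$ of $u$ is complex tangential.
Since $|X\varphi|\le C(\ell|X|+|XL|/L)$, Lemma \ref{hessian} gives
$|X\varphi|^2\le C\ell\,H\varphi(X)$. By \eqref{levi},
\begin{equation*}
|Y|^2\le R^2\big(\mathcal L+|X\varphi|^2\big)\le C\ell R^2\mathcal L,
\qquad \ell|X|^2\le2\mathcal L .
\end{equation*}
As $\ell^2R^2$ is bounded, it follows that
\begin{equation}
\label{bdry}
\ell|u|^2\le C\mathcal L\qquad\text{on }b\Omega^+\setminus\Sigma .
\end{equation}

The Morrey--Kohn identity \cite[Proposition 2.4]{St10} says that $Q(u)$ is the
sum of the squared norms of all antiholomorphic derivatives of the coefficients
of $u$, plus $\int_{b\Omega^+}\mathcal L\,d\sigma/|\nabla r|$. The $w$-gradient
of $r$ has length $2/R$, so the coarea formula gives
\begin{equation}
\label{MK}
Q(u)\ge\int_{\Omega^+}|\dbar_wu|^2\,dV
 +\int_\Omega\frac{R}{2}\int_{|w|=R}\mathcal L\,d\sigma(w)\,dV(z),
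\end{equation}
where $\dbar_w$ acts on each coefficient.

Every smooth function $h$ on a closed ball $\{|w|\le R\}$ satisfies
\begin{equation}
\label{ball}
\int_{|w|<R}|h|^2\le CR\int_{|w|=R}|h|^2\,d\sigma+CR^2\int_{|w|<R}|\dbar h|^2 .
\end{equation}
To see this, write $h=h_0+h_1$ with $h_1$ harmonic and $h_0=0$ on the sphere.
The forms $\dbar h_0$ and $\dbar h_1$ are orthogonal, so
$\|\nabla h_0\|=2\|\dbar h_0\|\le2\|\dbar h\|$. Now use Poincar\'e's inequality
for $h_0$ and the subharmonicity of $|h_1|^2$.

Apply \eqref{ball} to the coefficients of $u$ on each fiber, multiply by
$\ell(z)$, and integrate over $\Omega$. Since $\ell R^2\le1$, the proposition
follows from \eqref{bdry} and \eqref{MK}.
\end{proof}

\begin{proof}[Proof of part (b)]
Let $Q(u)\le1$. Given $M$, choose $\chi\in C_0^\infty(\Omega)$ with
$0\le\chi\le1$ and $\chi=1$ where $\ell\le M$. Proposition \ref{basic} gives
$\|u\|^2\le C$ and $\|(1-\chi)u\|^2\le C/M$. The support of $\chi(z)u$ meets
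$b\Omega^+$ only in a fixed compact set of strongly pseudoconvex points. The
subelliptic estimate at such points \cite[Chapter 3]{St10} bounds the
$W^{1/2}$ norm of $\chi u$ by a constant depending only on $\chi$. By Rellich's
lemma, $\{Q\le1\}$ is totally bounded in $L^2$. Hence $N_1$ is compact
\cite[Proposition 4.2]{St10}.

On a smoothly bounded pseudoconvex domain, compactness of $N_1$ implies
compactness of every $N_q$ \cite[Proposition 4.5]{St10}. It also implies that
$N_1$ is bounded on every $W^s$ (\cite{KN65}, \cite[Theorem 4.6]{St10}), and
then so is the Bergman projection \cite{BS90}.
\end{proof}

By \eqref{FR} with $d=1$, we obtain on $\Omega$ itself a regular projection
that is orthogonal for a logarithmic weight.

\begin{cor}
Let $v=L^{-1-|z|^2}$. Then $P_v$ preserves $C^\infty(\overline\Omega)$, and for
every integer $k\ge0$ it is bounded for the norm
$\big(\sum_{|\gamma|\le k}\int_\Omega|D^\gamma f|^2v\,dV\big)^{1/2}$.
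\end{cor}

\section{The boundary near a winding annulus}
\label{annulus}

From now on $\Omega\subset\C^2$ is as in part (c). We allow $d\ge0$ and put
$v=L^{-d}$. Thus $d=0$ corresponds to $\Omega$, and $d\ge1$ to $\Omega^-$. The
function $-\log v$ is plurisubharmonic.

We may assume that the annulus lies in $\{z_1=0\}$. We enlarge it to a connected
component $A$ of $b\Omega\cap\{z_1=0\}$. On $A$ we have $\rho_{z_2}=0$, so the
inner normal is a unit vector in the $z_1$-plane. By pseudoconvexity its
argument is harmonic along $A$ \cite{BF78}. Being also radial, the argument has
the form
\begin{equation*}
\vt=c\log|z_2|^2+c',\qquad c\ne0 .
\end{equation*}
The normal is continuous, so $A$ does not reach $z_2=0$. After a rotation of
$z_1$ we have $A=\{z_1=0,\ |\vt|\le a\}$ for some $a>0$. We use $\vt$ in place
of $|z_2|$ as a coordinate, and write $(z_1,\vt)$ for the corresponding circle.

\begin{lemma}
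\label{fill}
There is $\epsilon>0$ with the following property. Suppose that
$|z_1|<\epsilon$, that $|\vt_1|,|\vt_2|\le a+\epsilon$, and that
$0<\vt_2-\vt_1\le3\pi/4$. If the circles $(z_1,\vt_1)$ and $(z_1,\vt_2)$ lie in
$\Omega$ (respectively $\overline\Omega$), then so does the annulus between
them. Moreover, $\rho(0,\vt)>0$ for $a<|\vt|\le a+\epsilon$.
\end{lemma}

\begin{proof}
Let $\mathbf n=e^{i(\vt_1+\vt_2)/2}$, and let $A_\delta$ be the annulus
translated by $\delta\mathbf n$ in the variable $z_1$. There are
$c_0,\delta_0>0$ such that, for small $\epsilon$, the derivative of $\rho$ in
the direction $\mathbf n$ is at most $-c_0$ on $A_\delta$ for
$0\le\delta\le\delta_0$. Also $\rho\le C\epsilon$ on $A_0$. Hence
$A_{\delta_0}\subset\Omega$ if $\epsilon$ is small enough. The boundary circles
of $A_\delta$ lie in $\Omega$ for $0<\delta\le\delta_0$, and also for $\delta=0$
in the first case. The continuity principle gives $A_\delta\subset\Omega$ for
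the same values of $\delta$. This proves the first assertion.

Suppose that $\rho(0,\vt_2)\le0$ with $a<\vt_2\le a+\epsilon$. Take $z_1=0$ and
$\vt_1$ slightly less than $a$. The function $-(-\rho)^\eta$ is subharmonic on
$A_0$, as a uniform limit of its restrictions to the $A_\delta$. It attains its
maximum $0$ at interior points, so $A_0\subset b\Omega$. This contradicts the
choice of $A$. The other end is treated in the same way.
\end{proof}

For small $x_0\le-2$, to be decreased finitely many times, put
\begin{equation*}
U=\Omega\cap\{|z_1|<e^{x_0},\ |\vt|<a+\epsilon\}.
\end{equation*}
By Lemma \ref{fill}, $U$ is open and closed in $\Omega\cap\{|z_1|<e^{x_0}\}$.
In particular it is pseudoconvex. Also $z_1\neq0$ on $U$. Consider the expansion
\begin{equation*}
\rho(z_1,\vt)=\rho(0,\vt)+2\re\big(\rho_{z_1}(0,\vt)z_1\big)+O(|z_1|^2),
\qquad\rho(0,\vt)\ge0 .
\end{equation*}
It shows that there is a branch $\zeta=x+iy=\log z_1$ on $U$ with the following
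two properties, as $x\to-\infty$.
\begin{enumerate}
\item[$i)$] On $U$ we have $|\vt|\le a+o(1)$, $\ |y-\vt|\le\pi/2+o(1)$ and
$L\ge|x|-C$.
\item[$ii)$] If $(y,\vt)$ ranges over a compact subset of
$\{|\vt|<a,\ |y-\vt|<\pi/2\}$, then $(e^\zeta,\vt)$ eventually lies in $U$, and
$L=|x|+O(1)$ there.
\end{enumerate}

For each $\zeta$, the set $I_\zeta$ of values of $\vt$ taken on $U$ over $\zeta$
is an interval. Indeed, two points of $I_\zeta$ at distance at most $3\pi/4$ are
joined in $I_\zeta$ by Lemma \ref{fill}. If they are farther apart, their
midpoint lies in $I_\zeta$ by $i)$ and $ii)$, and is within $3\pi/4$ of both.
Consequently a rotation invariant function on $U$ that is holomorphic in $z_2$
is a function of $\zeta$ on the open set $D=\zeta(U)\subset\C$.

We say that a function $G$ has \emph{frequency $-1$} if $z_2G$ is rotation
invariant. If such a $G$ is holomorphic on $U$, then $g=z_1z_2G$ is a
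holomorphic function on $D$. After multiplying the volume element by a constant,
we have
\begin{equation*}
\int_U|G|^2v\,dV=\int_D|g|^2\omega,
\qquad\omega(\zeta)=\int_{I_\zeta}L^{-d}\,d\vt .
\end{equation*}
Here and below, integrals over planar sets are taken with respect to $dx\,dy$.
We extend $\omega$ by zero off $D$, and put
\begin{equation*}
\lambda(x)=|x|^{-d},\qquad\beta=a+\pi/2,\qquad
\omega_0=\chi_{(-a,a)}*\chi_{(-\pi/2,\pi/2)} .
\end{equation*}
By $i)$ and $ii)$, we have $|y|\le\beta+o(1)$ on $D$, and
\begin{equation}
\label{omega}
\omega\le C\lambda(x),\qquad
\omega(x+iy)/\lambda(x)\to\omega_0(y)\quad
\text{uniformly in $y$ as }x\to-\infty .
\end{equation}
The function $\lambda$ is nondecreasing on $x\le-1$, and there
\begin{equation}
\label{slow}
\lambda(x)\le(1+|x-x'|)^d\lambda(x').
\end{equation}

\begin{lemma}
\label{taylor}
Let $F\in C^\infty(\overline\Omega)$ be holomorphic and of frequency $-1$, and
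let $J\geq1$. There are numbers $b_0,\dots,b_{J-1}$, depending linearly on $F$,
such that $z_2F=\sum_{k<J}b_kz_1^k+O(|z_1|^J)$ on $U$.
\end{lemma}

\begin{proof}
The function $h=z_2F$ and its $z_1$-derivatives are annihilated by
$\partial/\partial z_2$. Hence $b_k=\partial_{z_1}^kh/k!$ is constant on $A$.

Let $(z_1,\vt)\subset U$ with $|z_1|$ small. Let $\vt'$ be the point of $[-a,a]$
nearest to $\vt$, and put $z_1'=z_1+2|z_1|e^{i\vt'}$. The segment $[z_1,z_1']$
at level $\vt$ lies in $U$, because $\rho$ decreases along it. The segment
$(0,z_1']$ at level $\vt'$ lies in $U$, because
$\re(z_1'e^{-i\vt'})\ge|z_1'|/3$. The circles $(z_1',\vt)$ and $(z_1',\vt')$ lie
over the same $\zeta$. Thus $h$, as a function of $z_1$, is continued from $0$
to $z_1$ along a path of length at most $5|z_1|$ on which its derivatives are
bounded. Taylor's formula along this path gives the claim.
\end{proof}

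\begin{lemma}
\label{horm}
There is a constant $C_0$ with the following property. Let $s\in\R$, and let
$\psi(x)>0$ be smooth with $|(\log\psi)''|\le1$. For every smooth $\gamma$ on
$D$ for which the right side below is finite, there is $u$ on $D$ with
$u_{\overline\zeta}=\gamma$ and
\begin{equation*}
\int_D|u|^2e^{2sx}\psi^{-1}\omega\le C_0^2\int_D|\gamma|^2e^{2sx}\psi^{-1}\omega .
\end{equation*}
\end{lemma}

\begin{proof}
Use $(\zeta,z_2)$ as coordinates on $U$. The weight
\begin{equation*}
\Phi=d\log L-2sx+\log\psi+y^2+|z_2|^2
\end{equation*}
has complex Hessian at least $1/4$ times the identity. H\"ormander's theorem
\cite[Lemma 4.4.1]{Ho} solves $\dbar u=\gamma\,d\overline\zeta$ on $U$ with
$\int|u|^2e^{-\Phi}\le C\int|\gamma|^2e^{-\Phi}$. After averaging over the
rotations, $u$ is a function of $\zeta$. Finally, $y$ and $\log|z_2|$ are
bounded on $U$.
\end{proof}

\section{The limit problem on a strip}
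\label{strip}

Let $S=\{|y|<\beta\}$. The weight $\omega_0$ is positive on $S$, and
\begin{equation*}
m(\sigma):=\int e^{2i\sigma y}\omega_0(y)\,dy
 =\frac{\sin(2a\sigma)\,\sin(\pi\sigma)}{\sigma^2}.
\end{equation*}
The zeros of $m$ correspond to the poles studied in \cite{Ba92,BEP}. We fix an
integer $J\ge\pi/(2a)$ and a number $s\in(J,J+1)$ with $m(s)\ne0$. Then $m$ has
no zeros on the line $\re\sigma=s$. It has at least $J+1$ zeros in $(0,s)$,
counted with multiplicity, namely $1,\dots,J$ and $\pi/(2a)$.

For $\xi\in\R$, put $g_\xi(\zeta)=e^{-(\zeta-\xi)^2}$.

\begin{lemma}
\label{model}
Let $f$ be holomorphic on $S$, and suppose that
\begin{equation}
\label{growth}
\sup_{\tau\in\R}\int_{S\cap\{|x-\tau|\le1\}}|f|^2e^{-2sx}\omega_0<\infty .
\end{equation}
\begin{enumerate}
\item[$i)$] If $\int_Sg_\xi\overline f\,\omega_0=0$ for all $\xi$, then $f=0$.
\item[$ii)$] If $\int_S|f|^2\omega_0<\infty$ and
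$\int_Sg_\xi\overline f\,\omega_0=\sum_{j=0}^J\overline c_j\,g_\xi(j)$ for all
$\xi$, then $c_0=\dots=c_J=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{growth}, $f=O(e^{sx})$ on every smaller strip. Shifting each
horizontal line to the real axis, we obtain
\begin{equation*}
\int_Sf\,\overline{g_\xi}\,\omega_0=\int_\R f(x)k(x-\xi)\,dx,
\qquad k(x)=\int e^{-(x-2iy)^2}\omega_0(y)\,dy .
\end{equation*}
For all $\sigma\in\C$ we have
$\int k(x)e^{\sigma x}dx=\sqrt\pi\,e^{\sigma^2/4}m(\sigma)$.

In case $i)$, the bounded function $f(x)e^{-sx}$ annihilates all translates of
$k(x)e^{sx}\in L^1(\R)$. The Fourier transform of the latter has no zeros. By
Wiener's theorem its translates span a dense subspace of $L^1(\R)$, so $f=0$.

In case $ii)$ we have $|f(x)|\le C\min(1,e^{sx})$ on $\R$. Therefore
$\hat f(\sigma)=\int f(x)e^{-\sigma x}dx$ is holomorphic for $0<\re\sigma<s$.
Conjugate the hypothesis, multiply by $e^{-\sigma\xi}$, and integrate in $\xi$.
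This gives
\begin{equation*}
\hat f(\sigma)\,m(\sigma)=\sum_{j=0}^Jc_je^{-j\sigma}.
\end{equation*}
The right side is a polynomial of degree at most $J$ in $e^{-\sigma}$. It has at
least $J+1$ real zeros, counted with multiplicity, and so it vanishes
identically.
\end{proof}

\section{Failure of Condition $R$}
\label{minus}

\begin{thrm}
\label{kernel}
Let $\Omega\subset\C^2$ be a smoothly bounded pseudoconvex Hartogs domain whose
boundary contains a winding annulus. Let $v=L^{-d}$ with $d\ge0$. Then there is
$p\in\Omega$ such that $K_v(\cdot,p)\notin C^\infty(\overline\Omega)$.
\end{thrm}

\begin{proof}
Assume that every $K_v(\cdot,p)$ is smooth on $\overline\Omega$. Decrease $x_0$
so that $|y|<\beta+1/(10s)$ on $D$, and put
\begin{equation*}
\beta'=\beta-1/(10s),\qquad x_1=x_0-2 .
\end{equation*}
Let $t$ be large and negative, with $t+J+1<x_1$. Constants $C$ do not depend on
$t$, nor on the parameter $\tau$ introduced below.

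\smallskip
\emph{Step 1. A rapidly decaying combination of kernels.}
Let $c=(c_0,\dots,c_J)$ be a unit vector. There is a holomorphic
$F\in L^2(\Omega,v)$ of frequency $-1$ such that
\begin{equation}
\label{repro}
\int_\Omega G\overline F\,v\,dV
 =\lambda(t)\sum_{j=0}^J\overline c_j\,(z_1z_2G)(t+j)
\end{equation}
for all holomorphic $G\in L^2(\Omega,v)$ of frequency $-1$. On the right,
$z_1z_2G$ is regarded as a function of $\zeta$. The function $F$ depends
linearly on $c$. It is a combination of the frequency $-1$ components of
finitely many functions $K_v(\cdot,p)$, and so it is smooth on
$\overline\Omega$.

By \eqref{omega} and the mean value inequality, holomorphic functions $g$
satisfy
\begin{equation}
\label{mean}
\lambda(t)|g(t+j)|^2\le C\int_{|\zeta-t-j|<1}|g|^2\omega .
\end{equation}
Hence $\|F\|_{L^2(\Omega,v)}^2\le C\lambda(t)$.

We choose $c=c(t)$ so that the $J$ numbers $b_k$ of Lemma \ref{taylor} vanish.
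Then $f=z_1z_2F$ is $O(e^{(J+1)x})$ on $D$. Thus
\begin{equation}
\label{fbounds}
\int_D|f|^2\omega\le C\lambda(t),\qquad\int_D|f|^2e^{-2sx}\omega<\infty .
\end{equation}
The second statement is only qualitative. Steps 2--4 turn it into an estimate
that is uniform in $t$.

\smallskip
\emph{Step 2. Local test functions.}
We claim that if $g$ is holomorphic on $D$ and
$\int_D|g|^2e^{2sx}\omega<\infty$, then
\begin{equation}
\label{local}
\Big|\int_Dg\overline f\,\omega-\lambda(t)\sum_j\overline c_j\,g(t+j)\Big|
\le C\lambda(t)^{1/2}\Big(\int_{D\cap\{x>x_1\}}|g|^2\omega\Big)^{1/2}.
\end{equation}
We may replace $g$ by $e^{-\delta\zeta^2}g$ and let $\delta\to0$ afterwards,
since $g\overline f\omega$ is integrable by \eqref{fbounds}. So assume that
$\int_D|g|^2\omega<\infty$.

Let $\chi(x)$ be a smooth cutoff equal to $1$ for $x\le x_1$ and to $0$ for
$x\ge x_1+1$. The function $\chi g/(z_1z_2)$ extends by zero to a smooth
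function on $\Omega$. By H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} there is
$u$ on $\Omega$ with
\begin{equation*}
\dbar u=\dbar\big(\chi g/(z_1z_2)\big),\qquad
\|u\|_{L^2(\Omega,v)}^2\le C\int_{D\cap\{x>x_1\}}|g|^2\omega .
\end{equation*}
We may take $u$ of frequency $-1$. Apply \eqref{repro} to
$G=\chi g/(z_1z_2)-u$. The function $u$ is holomorphic on $U\cap\{x<x_1\}$. By
\eqref{mean} and the bound for $F$, the two terms involving $u$ are at most
$C\lambda(t)^{1/2}\|u\|_{L^2(\Omega,v)}$. The integral of
$(1-\chi)g\overline f\omega$ is estimated by \eqref{fbounds}. This proves
\eqref{local}.

\smallskip
\emph{Step 3. The mass of $f$ does not concentrate at the edges of $D$.}
Put $\kappa=\min(1,1/(4C_0))$, with $C_0$ from Lemma \ref{horm}. For $\tau\le t$
let $\psi(x)=1/\cosh(\kappa(x-\tau))$. Then $|\psi'|\le\kappa\psi$ and
$|(\log\psi)''|\le1$. Define the dual norms
\begin{equation*}
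\|h\|^2=\int_D|h|^2e^{-2s(x-t)}\psi\,\omega,\qquad
\|h\|_*^2=\int_D|h|^2e^{2s(x-t)}\psi^{-1}\omega .
\end{equation*}
By \eqref{fbounds}, $\|f\|$ is finite. Let $f^\circ$ equal $f$ where
$|y|\le\beta'$ and $0$ elsewhere. We claim that
\begin{equation}
\label{coercive}
\|f\|\le C\|f^\circ\|+C\lambda(\tau)^{1/2}.
\end{equation}

Choose a smooth real function $\tilde y$ of $y$ that is locally constant for
$|y|\ge\beta'$ and satisfies $|\tilde y-y|\le\pi/(6s)$ on $D$. Put
\begin{equation*}
h=f\,e^{-2s(\zeta-t)}\,e^{2is\tilde y}\,\psi .
\end{equation*}
Then
\begin{equation*}
\|h\|_*=\|f\|,\qquad
\re\int_Dh\overline f\,\omega\ge\tfrac12\|f\|^2,\qquad
\|h_{\overline\zeta}\|_*\le C\|f^\circ\|+\kappa\|f\| .
\end{equation*}
By Lemma \ref{horm} we can write $h=g+u$, where $g$ is holomorphic and
\begin{equation*}
\|u\|_*\le C\|f^\circ\|+\tfrac14\|f\|,\qquad\|g\|_*\le C\|f\| .
\end{equation*}
For $x\ge t-1$ we have $e^{2s(x-t)}\psi(x)^{-1}\ge C^{-1}\psi(t)^{-1}$. Hence
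\eqref{mean}, \eqref{local} and \eqref{slow} give
\begin{equation*}
\Big|\int_Dg\overline f\,\omega\Big|
\le C\big(\lambda(t)\psi(t)\big)^{1/2}\|g\|_*
\le C\lambda(\tau)^{1/2}\|f\| .
\end{equation*}
Therefore
$\frac12\|f\|^2\le C\lambda(\tau)^{1/2}\|f\|+\|u\|_*\|f\|$, and
\eqref{coercive} follows.

Now define
\begin{equation*}
M=\sup_{\tau\le x_0}\ \frac1{\lambda(\tau)}
 \int_{D\cap\{|x-\tau|\le1\}}|f|^2e^{-2s(x-t)}\omega ,
\end{equation*}
and define $M^\circ$ in the same way with $f^\circ$ in place of $f$. Both are
finite, because $f=O(e^{(J+1)x})$. For $\tau\ge t$ the quantity under the
supremum is at most $C$, by \eqref{fbounds}. For $\tau\le t$, summing over unit
intervals and using \eqref{slow} gives
$\|f^\circ\|^2\le C\lambda(\tau)M^\circ$. Thus \eqref{coercive} yields
\begin{equation}
\label{MM}
M\le C(M^\circ+1).
\end{equation}

\smallskip
\emph{Step 4. Passing to the limit.}
Let $t\to-\infty$ along a sequence. Suppose we are given $\tau=\tau(t)\le t$ and
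$B=B(t)\ge1$ with $M\le CB^2$. Put
\begin{equation*}
f^*(\zeta)=B^{-1}e^{s(t-\tau)}f(\zeta+\tau),\qquad
\omega^*(\zeta)=\omega(\zeta+\tau)/\lambda(\tau).
\end{equation*}
By \eqref{omega} and \eqref{slow}, $\omega^*\to\omega_0$ locally uniformly and
$\omega^*\le C(1+|x|)^d$. For $\tau'\le x_0-\tau$ we have
\begin{equation}
\label{boxes}
\int_{|x-\tau'|\le1}|f^*|^2e^{-2sx}\omega^*
\le C\,\frac{\lambda(\tau+\tau')}{\lambda(\tau)}\le C(1+|\tau'|)^d .
\end{equation}
The quotient tends to $1$ for each fixed $\tau'$. Along a subsequence, $f^*$
therefore converges locally uniformly on $S$ to a function $f_\infty$ satisfying
\eqref{growth}. Moreover,
\begin{equation*}
\int g_\xi\overline{f^*}\omega^*\longrightarrow
\int_Sg_\xi\overline{f_\infty}\,\omega_0 .
\end{equation*}
Indeed, by \eqref{boxes} and the Cauchy--Schwarz inequality, the region where
$|x|$ is large contributes uniformly little. So does the region where $|x|$ is
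bounded and $|y|$ is close to $\beta$, since it has small area.

On the other hand, \eqref{local} applied to $g_\xi(\zeta-\tau)$ gives, for fixed
$\xi$,
\begin{equation}
\label{pairing}
\int g_\xi\overline{f^*}\omega^*
=\frac{e^{s(t-\tau)}\lambda(t)}{B\,\lambda(\tau)}
\Big(\sum_j\overline c_j\,g_\xi(t-\tau+j)
+O\big(|t|^{d/2}e^{-(x_1-\tau)^2/2}\big)\Big).
\end{equation}
Since $\tau\le t<x_1$, the right side is $O(1/B)$, by \eqref{slow} and the
Gaussian decay in $t-\tau$. There are two cases.

\emph{Case $i)$: $M^\circ\to\infty$ along some sequence.} Take $B^2=M^\circ$,
which is allowed by \eqref{MM}. Choose $\tau$ at which the quantity defining
$M^\circ$ exceeds $M^\circ/2$. Then $\tau<t$ eventually, and
\begin{equation*}
\int_{|x|\le1,\ |y|\le\beta'}|f^*|^2e^{-2sx}\omega^*\ge\tfrac12 .
\end{equation*}
This rectangle is a compact subset of $S$, so $f_\infty\ne0$. But
\eqref{pairing} shows that
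$\int_Sg_\xi\overline{f_\infty}\,\omega_0=0$ for all $\xi$. This contradicts
Lemma \ref{model} $i)$.

\emph{Case $ii)$: $M^\circ$ stays bounded.} By \eqref{MM} we may take $B=1$ and
$\tau=t$. We may also assume that $c(t)$ converges to a unit vector $c$. By
\eqref{fbounds}, $\int_S|f_\infty|^2\omega_0<\infty$. By \eqref{pairing},
\begin{equation*}
\int_Sg_\xi\overline{f_\infty}\,\omega_0=\sum_j\overline c_j\,g_\xi(j)
\qquad\text{for all }\xi .
\end{equation*}
This contradicts Lemma \ref{model} $ii)$, and the theorem is proved.
\end{proof}

\begin{proof}[Proof of part (c)]
By Theorem \ref{kernel} and \eqref{FR}, each of $\Omega$ and $\Omega^-$ has an
interior point $q$ for which the Bergman kernel $K(\cdot,q)$ is not smooth up to
the boundary. By the mean value property, $K(\cdot,q)$ is the Bergman projection
of any function in $C_0^\infty$ that is radial about $q$, is supported in a
small ball, and has integral one.
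\end{proof}

\section{Remarks}

Take $\Omega=\mathcal W$. The Main Theorem then gives a pair of domains
$\Omega^+\subset\Omega^-$ in $\C^{2+d}$, for every $d\ge1$, of which the first
has compact $\dbar$-Neumann operators and the second fails Condition $R$. They
have the same weakly pseudoconvex set and the same Taylor expansions at all of
its points. In particular they have the same Levi null spaces, D'Angelo forms
and boundary complex curves. No condition stated in terms of such data can be
both necessary and sufficient for Condition $R$, or for Sobolev regularity of
the Bergman projection, in dimension three or more.

The difference between the two domains can be described informally in terms of
poles. On $\Omega^-$ the volume of the fiber is asymptotically constant along
the annulus, so the limit weight is $\omega_0$ and the zeros of $m$ persist. On
$\Omega^+$ the volume contains the factor $e^{-d\ell|z|^2}$. This is Kohn's
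weight with a parameter that tends to infinity at the boundary, and it leaves no
limit weight spread along the annulus.

Part (c) uses the rotational symmetry twice. It reduces the problem to one
complex variable, and it makes the space of Taylor coefficients in Lemma
\ref{taylor} finite dimensional. We have not decided whether, for an arbitrary
smoothly bounded pseudoconvex domain in $\C^2$, a boundary curve with nonzero
Boas--Straube class forces the failure of Condition $R$. Part (b) shows that two
is the only dimension in which such a statement can hold.

\end{document}
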